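# Exceptional collections of finite mutation type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the exceptional collections whose morphism spaces have bounded dimension along the braid group orbit. Up to mutation, a connected one with at least three objects is of one of four kinds: a deformation of a graded gentle algebra, a collection in one of nine hereditary categories of type $E$, a triangular matrix algebra over the graded dual numbers, or a regrading of a collection of at most six sheaves on an elliptic curve. Nothing is assumed about degrees or higher products. As a consequence, the number of full exceptional collections modulo shifts and autoequivalences can be finite only for categories built from this list.

## 1. Introduction

Let $\mathcal D$ be a triangulated category with a full exceptional collection of length $n$, and let $G$ be a group of autoequivalences. Consider the number
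$$e_G(\mathcal D):=|\mathrm{FEC}(\mathcal D)/\langle G,\mathbb Z^n\rangle|$$
of full exceptional collections modulo $G$ and shifts. For a Dynkin quiver and trivial $G$, it is the degree of the Lyashko–Looijenga map of a simple singularity [De, ONSFR]. Otani–Shiraishi–Takahashi [OST] extended this equality to extended Dynkin quivers, with $G$ generated by spherical twists. Takahashi–Zhang [TZ] treated elliptic orbifolds, matching the degrees computed in [HR]. For Fukaya categories of surfaces, exceptional collections correspond to branched coverings [CHS], and [OST] proposes to count them by Hurwitz numbers.

This paper asks which other categories could admit such a count. Put $H(X,Y):=\bigoplus_p\mathrm{Hom}(X,Y[p])$. We say that an exceptional collection is of *finite mutation type* if the numbers $\dim H(E_i,E_j)$ are bounded on its braid group orbit. If $e_G(\mathcal D)$ is finite for some $G$, every full exceptional collection has this property. It holds automatically for $n\le 2$, and it can be checked on connected components.

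The first main result is the classification. The terms in it are defined in Sections 2 and 3.

**Theorem 1.1.** *For a connected exceptional collection $\mathcal E$ of length $n\ge3$, the following are equivalent.*

(a) *$\mathcal E$ is of finite mutation type.*

(b) *$\dim H(E_i,E_j)\le2$ holds in every mutation of $\mathcal E$.*

(c) *Some mutation of $\mathcal E$ is of one of the following types.*

- **(S)** *It specializes to the collection of projectives of a directed graded gentle algebra.*
- **(E)** *It generates the derived category of a quiver of type $E_6,E_7,E_8$, or of an orbifold projective line of type $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.*
- **(B)** *It is formal, with $H(E_i,E_j)=\mathbb C[\epsilon]/(\epsilon^2)$ for all $i<j$ and composition given by multiplication. The degree of $\epsilon$ is arbitrary.*
- **(Q)** *It is a regrading of the directed collection attached to $(\mathcal O_{p_1},\dots,\mathcal O_{p_r},\mathcal O_C)$ or $(\mathcal O_{p_1},\dots,\mathcal O_{p_r},\mathcal O_C,L)$. Here $C$ is an elliptic curve, $L$ is a line bundle of degree two, $r\le4$, and the points $p_i$ may coincide.*

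*In particular, only types* (S) *and* (B) *occur for $n\ge11$.*

Gentle algebras describe partially wrapped Fukaya categories of surfaces [HKK]. By Barmeier–Schroll–Wang [BSW], their $A_\infty$-deformations are Fukaya categories of orbifold surfaces. This is the geometric meaning of (S), although we do not use it. Type (B) and part of type (Q) do not come from surfaces (Proposition 7.1).

The second main result is the normal form on which the classification rests.

**Theorem 1.2.** *Let $(\mathcal A,E)$ be a connected exceptional collection satisfying* (b). *There is a mutation $\mathcal A'$ of $\mathcal A$ such that $(\mathcal A',E)$ is a tree collection.*

A tree collection consists of blocks placed at the vertices of a tree. Morphism spaces have dimension two inside a block, one between adjacent blocks, and zero otherwise.

**Corollary 1.3.** *Let $\mathcal D$ have a full exceptional collection of length $n$.*

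1. *If $e_G(\mathcal D)<\infty$ for some $G$, then $\mathcal D$ is a product of categories of rank at most two and categories generated by collections of types* (S), (E), (B), (Q).
2. *$\mathrm{FEC}(\mathcal D)/\mathbb Z^n$ is finite if and only if $\mathcal D$ is a product of derived categories of Dynkin quivers.*

The condition in (1) is necessary but not sufficient, because gradings can be unbounded along an orbit (Remark 7.2).

Theorem 1.1 is the counterpart for exceptional collections of the Felikson–Shapiro–Tumarkin classification of mutation-finite quivers [FST]. There too one finds surfaces and nine classes of type $E$. The numerical problem of finite braid orbits of Stokes matrices was posed by Dubrovin [Du, Appendix F] and studied in [Mi, St]; see [Eb] for singularities. It does not decide our problem, since the Euler form of a collection of infinite mutation type can be the identity matrix. The closest results in representation theory are the classifications of derived tame tree algebras by Brüstle [Br] and Geiss [Ge].

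Several ingredients have known models. Theorem 1.2 is analogous to Clebsch's normal form for simple branched coverings. Lemma 4.1 adapts the familiar rank three argument for quivers, and Lemma 2.3 is a version of Seidel's comparison of mutations with Hurwitz moves [Se]. The trees of Section 6.3 are close to the octopus quivers used in [OST].

**Notation.** The ground field is $\mathbb C$. Triangulated categories are equipped with dg enhancements, and the spaces $H(X,Y)$ between exceptional objects are finite dimensional.

## 2. Preliminaries

### 2.1. Exceptional collections

An exceptional collection $\mathcal E=(E_1,\dots,E_n)$ satisfies $H(E_i,E_i)=\mathbb C$ and $H(E_j,E_i)=0$ for $i<j$. It defines a directed dg category, which determines the triangulated category $\langle\mathcal E\rangle$ generated by $\mathcal E$. We identify two collections if their dg categories are quasi-equivalent after shifting the objects. The *Yoneda algebra* of $\mathcal E$ is $\bigoplus H(E_i,E_j)$.

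For $i<j$ put $d(E_i,E_j)=d(E_j,E_i):=\dim H(E_i,E_j)$. Two members are *orthogonal* if $d=0$, and *adjacent* otherwise. The collection is *connected* if its adjacency graph is connected.

The triangles
$$H(x,y)\otimes x\to y\to \mathcal L_xy,\qquad \mathcal R_yx\to x\to H(x,y)^*\otimes y \tag{2.1}$$
define an action of the braid group [Bo]. By a *mutation* of $\mathcal E$ we mean any member of its orbit under braids and shifts. Mutations preserve connectedness. We call $\mathcal E$ *$2$-bounded* if $d\le2$ in all its mutations.

For a collection $(\mathcal A,\mathcal B)$ and $y\in\mathcal B$, there is a triangle $M_y\to y\to\mathcal L_{\mathcal A}y$ with $M_y\in\langle\mathcal A\rangle$ and $H(\mathcal A,\mathcal L_{\mathcal A}y)=0$. We use three standard operations.

**(M1)** An object can be moved past its neighbours without changing it, at the cost of mutating them. Orthogonal neighbours are simply interchanged. Hence every mutation of a subcollection of $\mathcal E$ is a subcollection of a mutation of $\mathcal E$. In particular, subcollections inherit $2$-boundedness and finite mutation type.

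**(M2)** Let $\mathcal S$ be the Serre functor of $\langle\mathcal A\rangle$. Then $(\mathcal L_{\mathcal A}\mathcal B,\mathcal S\mathcal A)$ is a mutation of $(\mathcal A,\mathcal B)$. Its two parts are equivalent to $\mathcal B$ and $\mathcal A$, and naturally $H(\mathcal L_{\mathcal A}y,\mathcal Sx)\cong H(x,y)^*[-1]$.

**(M3)** Let $x,y$ be consecutive members with $d(x,y)=1$, and suppose that no member is adjacent to both. Replace the two by the single object $c=\mathcal R_yx$. The result is a subcollection of a mutation, and $d(c,w)=d(x,w)+d(y,w)$ for every other member $w$. We call this *contraction*.

**Lemma 2.1.** *Let $(\mathcal A,y,z)$ be an exceptional collection, and let $r$ be the rank of $H(y,z)\to H(M_y,M_z)$. In the mutation $(\mathcal L_{\mathcal A}y,\mathcal A,z)$ we have*
$$d(\mathcal L_{\mathcal A}y,z)=d(y,z)+\dim H(M_y,M_z)-2r.$$

*Proof.* Apply $H(-,z)$ to the triangle for $y$, and use $H(M_y,z)=H(M_y,M_z)$. ∎

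### 2.2. Specialization and regrading

A *family* is a directed $A_\infty$-category over $\mathbb C[\tau]$ whose morphism spaces are free of finite rank and whose fibres at $\tau\ne0$ are all equivalent. We say that the general fibre *specializes* to the fibre at $0$, and we use the same word for a finite chain of such steps. For example, multiplying the products $m_j$ of a minimal model by $\tau^{j-2}$ specializes any collection to its Yoneda algebra.

Suppose that a directed dg category has a second $\mathbb Z$-grading, called weight, which is preserved by the differential and by composition. Adding weight to degree, with the usual adjustment of signs, gives a *regrading*.

**Lemma 2.2.** *A collection is $2$-bounded if it specializes to a $2$-bounded collection, or if it is a regrading of one.*

*Proof.* Form mutations as twisted complexes, using morphism complexes in place of their cohomology in (2.1). In a family, each morphism space of a given mutation is then the cohomology of the fibre of a finite complex of free $\mathbb C[\tau]$-modules. Its dimension is upper semicontinuous. In the presence of weights, the construction gives weight-graded twisted complexes, and regrading only relabels the bidegrees of their morphism spaces. ∎

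### 2.3. Directed collections

Let $S_1,\dots,S_n$ be objects of a triangulated category. Keep their morphism complexes for $i<j$, only the scalars for $i=j$, and nothing for $i>j$. This defines the *directed collection* $\mathcal E(S_1,\dots,S_n)$.

**Lemma 2.3.** *Let $\Sigma$ be a class of objects closed under shifts and the operations (2.1). Suppose that for all $S,S'\in\Sigma$ we have $\dim H(S,S)=2$ and the pairing*
$$H(S',S)\otimes H(S,S')\to H(S,S)/\mathbb C\,\mathrm{id}$$
*is perfect. If $S_1,\dots,S_n\in\Sigma$, then every mutation of $\mathcal E(S_1,\dots,S_n)$ is the directed collection of another sequence in $\Sigma$.*

*Proof.* The tautological dg functor $\iota$ extends to twisted complexes. We show that the following property survives an elementary mutation: $\iota E_i\in\Sigma$, and $\iota$ is bijective on $H(E_i,E_j)$ for $i<j$.

Replace $(x,y)$ by $(y,c)$ with $c=\mathcal R_yx$. Then $\iota c=\mathcal R_{\iota y}\iota x\in\Sigma$. The five lemma handles all pairs except $(y,c)$. For that pair, consider
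$$H(\iota y,\iota x)\to H(x,y)^*\otimes H(\iota y,\iota y).$$
By perfectness, this map is injective and its image is complementary to $H(x,y)^*\otimes\mathrm{id}$. Hence $\iota$ identifies $H(y,c)=H(x,y)^*[-1]$ with $H(\iota y,\iota c)$. Left mutations are dual. ∎

## 3. Four families of collections

Let $\Gamma$ be a finite graph without loops whose edges are totally ordered. In $\mathcal D^b(\prod_p\mathbb C)$, with one factor for each vertex $p$, attach to an edge $f=pq$ an object
$$S_f=\mathbb C_p[n_{f,p}]\oplus\mathbb C_q[n_{f,q}],$$
where the $n_{f,p}$ are integers. Denote the resulting directed collection by $\mathcal E(\Gamma)$. For edges $f<g$, its morphism space has one basis element $\xi^p_{fg}$ for each common endpoint $p$. The differential vanishes, and
$$\xi^p_{gh}\,\xi^q_{fg}=\delta_{pq}\,\xi^p_{fh}.$$
These are the directed graded gentle algebras. Type (S) means that the collection specializes to some $\mathcal E(\Gamma)$.

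Let $T_n(e)$ be the Yoneda algebra in (B), with $\deg\epsilon=e$. The corresponding formal collection is the directed collection of $n$ copies of the free module over $\mathbb C[\epsilon]/(\epsilon^2)$. Types (E) and (Q) were described in Theorem 1.1.

**Proposition 3.1.** *Collections of types* (S), (E), (B) *and* (Q) *are $2$-bounded.*

*Proof.* (S) Let $\Sigma$ consist of the sums of two shifted simple objects at distinct vertices. If $S_f,S_g$ share exactly one vertex, then $\mathcal L_{S_f}S_g$ is a sum of shifted simples at the two other endpoints. If they share both, it is a sum of shifted simples at those two vertices. The same holds for $\mathcal R$. The pairing is perfect, so Lemmas 2.3 and 2.2 apply.

(B) Apply Lemma 2.3 to the shifts of the free module.

(E) These categories are hereditary, and their quadratic Euler forms $q$ are nonnegative [GL]. For an exceptional pair $(x,y)$ in a hereditary category, $H(x,y)$ lies in a single degree, by [HaR, Lemma 4.1]. So $d(x,y)=|\chi(x,y)|$. This is at most $2$ because $q([x]\pm[y])=2\pm\chi(x,y)\ge0$.

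(Q) By Lemma 2.2 we may ignore the regrading, and by (M1) we may assume that $L$ is present. Let $\Sigma$ consist of the shifts of simple sheaves on $C$. These are the spherical objects, so Serre duality and [Se] give the hypotheses of Lemma 2.3.

Simple sheaves on $C$ are stable. Therefore $\dim H(S,S')=|\chi(S,S')|$ if $\chi(S,S')\ne0$, and $\dim H(S,S')\in\{0,2\}$ otherwise. In coordinates $(a_1,\dots,a_r,b_1,b_2)$, the Euler form of the directed collection is
$$q=\sum_{i=1}^r\Big(a_i-\frac b2\Big)^2+\Big(1-\frac r4\Big)b^2,\qquad b=b_1+b_2.$$
It is nonnegative for $r\le4$, so $|\chi|\le2$ on exceptional pairs. ∎

This proves (c)$\Rightarrow$(b) in Theorem 1.1, and (b)$\Rightarrow$(a) is trivial.

## 4. Blocks and trees

### 4.1. Triples

Composition in an exceptional triple is a tensor with three factors. It has three flattenings, one for each factor.

**Lemma 4.1.** *In a connected triple of finite mutation type, the three numbers $d$ are, in some order,*
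$$(1,1,0),\quad(1,1,1),\quad(2,1,1)\quad\text{or}\quad(2,2,2).$$
*In the last two cases, all flattenings have rank $1$ and $2$ respectively.*

*Proof.* By (2.1), an elementary mutation keeps two of the numbers, say $a,b$, and replaces the third number $c$ by $ab+c-2r$. Here $r\le\min(ab,c)$ is the rank of the corresponding flattening. Each of the three numbers can be replaced in this way.

Choose a mutation with numbers $a\ge b\ge c$ whose sum is maximal. Connectedness gives $b\ge1$, and maximality gives $ab-c\le c$. So $(a,b,c)$ is $(1,1,1)$, $(2,1,1)$ or $(2,2,2)$.

Any triple $(a,b,0)$ mutates to $(a,b,ab)$. If the maximal sum is at most $4$, this leaves only the first three triples in the statement. If it is $6$, all numbers in the orbit are even, and only $(2,2,2)$ remains. The ranks follow from $ab+c-2r\le2$. ∎

In a connected collection of length at least three, every adjacent pair lies in a connected triple. Thus Lemma 4.1 proves (a)$\Rightarrow$(b). It also gives the following rule.

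**Twin rule.** *If $d(x,y)=2$ in a $2$-bounded collection, then $d(x,w)=d(y,w)$ for every other member $w$.*

A two-dimensional space of singular $2\times2$ matrices has a common kernel or a common image. So the ranks in Lemma 4.1 also imply:

$(*)$ *If $(x,y,w)$ is $2$-bounded and $d(x,y)=2$, then a general element of $H(x,y)$ induces a bijection $H(y,w)\to H(x,w)$.*

### 4.2. Blocks

From now on, collections are $2$-bounded unless stated otherwise. By the twin rule, "$x=y$ or $d(x,y)=2$" is an equivalence relation. Its classes are called *blocks*. A block is *light* if it has one object, and *heavy* otherwise.

**Lemma 4.2.** *Let $(x_1,\dots,x_k)$ be a block with $k\ge3$. There are identifications $H(x_i,x_j)=R$ for $i<j$ under which composition is multiplication, where $R=\mathbb C\times\mathbb C$ or $R=\mathbb C[\epsilon]/(\epsilon^2)$. In the first case the idempotents are homogeneous. In the second case the Yoneda algebra is $T_k(e)$ for some $e$, after shifts.*

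*Proof.* Choose a basis $1,s$ of $H(x_1,x_2)$ such that $1$ identifies $H(x_2,x_j)$ with $H(x_1,x_j)$ for all $j\ge3$. This is possible by $(*)$. By Lemma 4.1, $s$ acts on this plane as a non-scalar operator, so the plane is a cyclic module $\mathbb C[s]/(P_j)$.

For $3\le j<l$, the plane $H(x_j,x_l)$ injects into the space of homomorphisms between these modules. This forces $P_j=P_l$, and then the injection is bijective. Take $R=\mathbb C[s]/(P_j)$.

The lines of zero divisors are intrinsic and finite in number, so they are graded. In the second case, choose homogeneous units in the spaces $H(x_i,x_{i+1})$ and shift them to degree zero. ∎

Call a block *split* if it has at least three objects and $R=\mathbb C\times\mathbb C$. All other blocks are *unsplit*.

**Definition 4.3.** A *tree collection* is a $2$-bounded collection whose blocks are intervals and whose adjacency graph of blocks is a tree $T$.

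Let $v=(x_1,x_2,\dots)$ be a heavy block of a tree collection, and let $y$ belong to an adjacent block $w$. The lines $H(x_i,y)$, or $H(y,x_i)$, form a module over the Yoneda algebra of $v$. Each $H(x_i,x_j)$ acts nontrivially, by Lemma 4.1. A homomorphism between two such modules that is nonzero at one $x_i$ is therefore an isomorphism. By Lemma 4.1 again, the module depends only on $w$, up to shift.

The annihilator of this module in $H(x_1,x_2)$ is a graded line. We call it the *point* of $w$ at $v$.

If $|v|\ge3$, the actions are nonzero linear forms $f_{ij}$ on $R$ with $f_{il}(ab)=f_{ij}(a)f_{jl}(b)$. Their kernels are thus one and the same maximal ideal. So *at most two points occur at a split block, and only one occurs at an unsplit block of size at least three.*

Applying (M2) to the first block reverses all edges at a source of $T$. Any two orientations of a tree are related by such steps. Together with (M1), this shows that *the blocks of a tree collection can be put in any order by a mutation which preserves $T$, the Yoneda algebra of each block, and all points.* We reorder freely.

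### 4.3. Unsplit blocks

Let $B=(x_1,\dots,x_k)$ be any exceptional collection with Yoneda algebra $T_k(e)$. A *point module* is an object $M\in\langle B\rangle$ such that all $H(x_i,M)$ are lines, $\epsilon$ acts by zero, and $1$ acts bijectively.

If $y$ follows an unsplit block and is adjacent to it, then $M_y$ is a point module. For $k=2$, we choose $\epsilon$ to span the point of $y$.

**Lemma 4.4.**

1. *A point module $M$ exists and is unique up to shift. Moreover $H(M,M)\cong\mathbb C[u]/(u^k)$ with $\deg u=1-e$.*
2. *The pair $(B,M)$ is determined up to equivalence by $k$ and $e$. In particular, $B$ is formal.*
3. *A model for $B$ is the directed collection of $k$ copies of the $\mathbb C[t]$-module $\mathbb C$, where $\deg t=1-e$. In this model $M=\mathbf R\mathrm{Hom}(-,\mathbb C[t])$, and multiplication gives $\mathbb C[t]/(t^k)\cong H(M,M)$.*

*Proof.* (1) The prescribed $T_k(e)$-module $M_0$ has the projective resolution
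$$0\to P_1\xrightarrow{\epsilon}P_2\xrightarrow{\epsilon}\cdots\xrightarrow{\epsilon}P_k\to M_0\to0.$$
So $\mathrm{Ext}^*(M_0,M_0)=\mathbb C[u]/(u^k)$, where $u^r\in\mathrm{Ext}^r$ has total degree $r(1-e)$.

The obstructions to extending $M_0$ to an $A_\infty$-module lie in $\mathrm{Ext}^r$ with $r\ge3$, in total degree $2$. These groups vanish, so $M$ exists.

For point modules $M,M'$, consider the multiplicative Eilenberg–Moore spectral sequence
$$\mathrm{Ext}^*(M_0,M_0)\Rightarrow H(M,M').$$
A nonzero differential $d_r$ with $r\ge2$ would require $r(1-e)=1$. So the spectral sequence degenerates. The identity of $M_0$ lifts to an isomorphism, and a lift of $u$ generates $H(M,M)$ and has vanishing $k$-th power.

(2) Use induction on $k$; the case $k=1$ is clear. Let $B'=(B,x)$ have length $k+1$. Regard its point module as an additional object $y$. The directed category $(x,y)$ is free on one arrow. So $(B,x,y)$ is determined by $B$ and the arrow $M_x\to M_y$ in $\langle B\rangle$.

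This arrow is surjective on cohomology, and its fibre is a point module. It therefore sits in a triangle whose next map is a homogeneous element $\psi\in H(M,M)$ vanishing on cohomology. For $k=1$ we have $\psi=0$.

For $k\ge2$, the class of $\psi$ in $\mathrm{Ext}^1(M_0,M_0)$ is the class of the extension $H(-,x)$. It is nonzero because $\epsilon$ acts nontrivially on $H(-,x)$. Hence $\psi$ is $u$ times a unit of degree zero, and the arrow is unique up to isomorphism.

(3) The model has the required cohomology. The cone of $t\colon\mathbb C[t]\to\mathbb C[t]$ is $\mathbb C$. As in (2), it follows that $t$ acts on $M$ as $u$ times a unit. ∎

## 5. Proof of Theorem 1.2

We use induction on the length. The case of one object is trivial.

### 5.1. Case where $E$ acquires a twin

Suppose that some mutation of $\mathcal A$ contains an object $G$ with $d(G,E)=2$. By (M1) we may write the collection as $(\mathcal A_0,G,E)$. The twin rule shows that $(\mathcal A_0,G)$ is connected. By induction, a mutation of $\mathcal A_0$ makes it a tree collection. By the twin rule again, $E$ simply joins the last block.

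### 5.2. The remaining case

Now $f(G):=d(G,E)$ is $0$ or 1 for every member $G$ of every mutation of $\mathcal A$. Since $f$ agrees with $\chi(-,E)$ modulo $2$, we have
$$f(\mathcal R_YX)\equiv f(X)+d(X,Y)f(Y)\pmod2. \tag{5.1}$$
Choose a mutation of $\mathcal A$ in which the number $r$ of objects with $f=1$ is minimal. By (5.1), these objects can be moved to the right. So we may assume
$$\mathcal A=(\mathcal A_0,G_1,\dots,G_r),\qquad H(\mathcal A_0,E)=0,\qquad f(G_i)=1.$$

*All the numbers $d(G_i,G_j)$ are even.* Otherwise choose $i<j$ with $d(G_i,G_j)=1$ and $j-i$ minimal. Move $G_j$ to the left without changing it. By (5.1), the objects between $G_i$ and $G_j$ keep $f=1$, while $G_i$ is replaced by an object with $f=0$. This contradicts the minimality of $r$.

Thus the $G_i$ form mutually orthogonal blocks. No member of a mutation of $\mathcal A_0$ belongs to one of these blocks, by the twin rule applied to $E$.

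*Distinct blocks among the $G_i$ lie in distinct components of $\mathcal A$.* Otherwise take a shortest path $G,X_1,\dots,X_s,G'$ joining two such blocks. Then $s\ge1$, all $X_i$ lie in $\mathcal A_0$, and the path has no chords. Each edge of the path has $d=1$, since an edge with $d=2$ would give a shortcut by the twin rule.

Pass to the subcollection formed by this path and $E$. By (M1) and (M3), we can contract the $X_i$ to one object $X$. After interchanging $G,G'$ if necessary, we get a collection $(X,G,G',E)$ with
$$d(X,G)=d(X,G')=1,\qquad d(G,G')=d(X,E)=0.$$
The object $X'=\mathcal R_{G'}\mathcal R_GX$ is the fibre of a map from $X$ to a sum of shifts of $G$ and $G'$. Hence $d(X',E)=2$. But $X'$ occurs in a mutation of $\mathcal A$ by (M1), a contradiction.

Since $(\mathcal A,E)$ is connected, each component of $\mathcal A$ now has the form $(\mathcal A_c,B_c)$. Here $\mathcal A_c\subset\mathcal A_0$, and $B_c$ is exactly one block of the $G_i$. Make the components consecutive. Apply the induction hypothesis to $\mathcal A_c$ together with the first object of $B_c$. The other objects of $B_c$ follow by the twin rule, so each component becomes a tree collection. The object $E$ is adjacent only to the last block of each of these trees. Hence the whole collection is a tree collection. ∎

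## 6. Proof of Theorem 1.1

It remains to prove (b)$\Rightarrow$(c). By Theorem 1.2 we may assume that $\mathcal E$ is a tree collection, with tree $T$.

If $T$ is a single unsplit block, then $\mathcal E$ is of type (B) by Lemmas 4.2 and 4.4. We exclude this case from now on.

### 6.1. Restrictions on the tree

**Lemma 6.1.** *The tree $T$ is a Dynkin or extended Dynkin diagram. If all blocks are light, then $\langle\mathcal E\rangle$ is the derived category of a quiver with underlying graph $T$.*

*Proof.* Keep one object in each block, and order them so that $T$ has a bipartite orientation. After shifts, all morphisms have degree zero and no two non-identity morphisms are composable. This proves the second statement.

If the first statement fails, $T$ contains an extended Dynkin subtree $T'$ and a further vertex $w$ adjacent to it. Put $w$ last. By [GL], $T'$ generates the derived category of an orbifold projective line. The braid group acts transitively on its full exceptional collections up to shifts [CB]. So some mutation of $T'$ contains the pair $(\mathcal O,\mathcal O(\vec c))$, whose morphism space is a plane in degree zero.

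The class $\delta=[\mathcal O(\vec c)]-[\mathcal O]$ is a nonzero radical vector. All its coordinates in the basis given by $T'$ are therefore nonzero. As $w$ is adjacent to exactly one vertex of $T'$, we get $\chi(\delta,w)\ne0$. But $(*)$ gives $\chi(\delta,w)=0$. ∎

**Lemma 6.2.** *Let $B_1,\dots,B_m$ be unsplit blocks of a tree collection, all adjacent to an object $y$. Then $\sum|B_i|\le4$. If equality holds, each light $B_i$ is a leaf of the tree.*

*Proof.* After discarding objects, suppose that the sum $s$ is $4$ or $5$. Some $B_i$ has size different from $3$. Let $x$ be its last object, and order the objects as $(\mathcal A,x,y,\dots)$, where $\mathcal A$ consists of the other $s-1$ objects of the blocks. Put $c=\mathcal R_yx$, and mutate to $(\mathcal A,y,c,\dots)$.

On every block not containing $x$, the module $M_c$ is a shift of $M_y$. The rest of the block of $x$ has size $0$, $1$, $3$ or $4$. On it, the cohomology of $M_c$ is the kernel of the surjection $H(-,x)\to H(-,y)$, so $M_c$ is again a point module.

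By Lemma 4.4, $\dim H(M_y,M_c)=s-1$. Lemma 2.1 then gives $d(\mathcal L_{\mathcal A}y,c)\in\{s-2,s\}$. Hence $s=4$, and this number is $2$.

Suppose that $x$ is light and that an object $w$ lies in a neighbour of $x$ other than the block of $y$. Then $d(c,w)=1$ and $d(\mathcal L_{\mathcal A}y,w)=0$. This contradicts the twin rule. ∎

**Lemma 6.3.** *Let $v$ be heavy, and let $b\ne v$ have valency at least three. Then $b$ has exactly two neighbours away from $v$, and both are light leaves.*

*Proof.* Keep two objects of $v$ and one object of each later vertex on the path from $v$ to $b$, including $b$. Keep also the blocks beyond $b$. Contract the chosen path objects to one object $y$ by (M3).

Apply Lemma 6.2 to $y$, taking at most two objects from each neighbouring block. A third neighbour, or a heavy one, would give a sum of at least five. So the sizes are $2,1,1$, and the two light blocks are leaves. ∎

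**Lemma 6.4.** *Suppose that two neighbours $g,h$ of a heavy block $v$ have the same point. Then both are leaves, and no third neighbour has that point.*

*If moreover $g$ contains two objects $y,y'$, put $v$ first and let $K$ consist of its first two objects. Then the map $H(y,y')\to H(M_y,M_{y'})$, computed in $\langle K\rangle$, is bijective.*

*Proof.* Take $y\in g$ and $z\in h$, and pass to a subcollection beginning with $(K,y)$. Put $y^*=\mathcal L_Ky$. Lemmas 2.1 and 4.4 give $d(y^*,z)=2$. By the twin rule, $d(y^*,w)=d(z,w)$ for every other member $w$.

If $w$ belongs to a neighbour of $g$ other than $v$, these two numbers are $1$ and $0$. If $w$ belongs to a third neighbour of $v$ with the same point, they are $2$ and $0$. Both are impossible, and the same argument applies to $h$.

For $w=y'$ we obtain $d(y^*,y')=0$. This is the last assertion, by Lemma 2.1. ∎

Call a tree collection a *star* if it consists of a centre with at most two objects and of unsplit leaves attached to the centre.

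**Lemma 6.5.** *The collection $\mathcal E$ is a star in each of the following cases:*

1. *some unsplit block has at least three objects;*
2. *two neighbours of a heavy block have the same point, and one of them is heavy.*

*Proof.* We start with an observation. Let $(y_1,y_2,y_3)$ lie in a split block, preceded by objects $\mathcal A$ of an adjacent block. One idempotent of $H(y_1,y_2)$ induces an isomorphism $M_{y_1}\to M_{y_2}$, up to shift. Its product with the opposite idempotent of $H(y_2,y_3)$ is zero. Therefore
$$H(y_2,y_3)\to H(M_{y_2},M_{y_3})\quad\text{is not injective.} \tag{6.1}$$

(1) Let $a$ be such a block. If $y,z$ belonged to two different neighbours of $a$, Lemmas 2.1 and 4.4 would give $d(\mathcal L_ay,z)=|a|\ge3$. So $a$ is a leaf; let $v$ be its neighbour. By Lemma 6.2, $v$ has at most one other neighbour, and that neighbour is a light leaf.

It remains to exclude $|v|\ge3$. Take three objects $\mathcal A$ of $a$, followed by $y_1,y_2,y_3\in v$. Each $H(M_{y_i},M_{y_j})$ has dimension three. By Lemma 2.1, $H(y_i,y_j)$ must inject into it. So $v$ is unsplit, by (6.1).

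Write $e_a,e_v$ for the degrees of $\epsilon$ in the two blocks. The elements $1\in H(y_i,y_j)$ identify the modules $M_{y_i}$. The element $\epsilon$ of $v$ then maps to a nonzero element of $\mathbb C[u]/(u^3)$ with square zero. This is a multiple of $u^2$, so $e_v=2(1-e_a)$.

Reversing the order of the two blocks gives $e_a=2(1-e_v)$. Hence $3e_a=2$, which is impossible.

(2) By (1), we may assume that all blocks of size at least three are split. Let $g,h$ have the same point at $v$, with $g$ heavy. Both are leaves by Lemma 6.4. By Lemma 6.3, either they are the only neighbours of $v$, or $h$ and one further neighbour are light leaves. By Lemma 6.4 and (6.1), neither $g$ nor $h$ is split.

Suppose that $v$ is split, with first objects $x_1,x_2,x_3$. The module $M_0$ defined by $g$ on these objects has a projective resolution $P_1\to P_2\to P_3$, whose two maps are the two idempotents. Applying $\mathrm{Hom}(-,M_0)$ gives
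$$\mathbb C\xrightarrow{0}\mathbb C\xrightarrow{\sim}\mathbb C.$$
The Eilenberg–Moore spectral sequence shows that $H(M_y,M_{y'})$, computed in $\langle x_1,x_2,x_3\rangle$, has dimension at most one for $y,y'\in g$. The bijection of planes in Lemma 6.4 factors through this space, a contradiction. So $|v|=2$. ∎

### 6.2. Case of a star

We show that a star is of type (Q). Put the centre last. Let the leaves be $B_i$, of sizes $k_i$. Lemma 6.2 gives $\sum k_i\le4$.

Let $y_1$ be the first object of the centre. By Lemma 4.4, we may identify $B_i$ with $k_i$ copies of $\mathbb C$ over a graded ring $\mathbb C[t_i]$, so that $y_1$ gives the free module.

If the centre has a second object $y_2$, it gives a shift of the free module on each $B_i$. We then have a graded map
$$\rho\colon V:=H(y_1,y_2)\longrightarrow\prod_i\big(\mathbb C[t_i]/(t_i^{k_i})\big)[n_i].$$
The directed category $(y_1,y_2)$ is free on $V$, so these data determine $\mathcal E$. A dg model is obtained by letting $V$ act on the free modules through homogeneous polynomials lifting $\rho$.

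Give the $t_i$, the elements of $V$, and the generators of the free modules weights equal to minus their degrees. The regraded collection is again a $2$-bounded star, in which all these degrees are zero. We may replace $\mathcal E$ by it.

If the centre is light, choose distinct points $p_i$ on any elliptic curve $C$. Then $\mathcal E$ is the directed collection of $k_i$ copies of each $\mathcal O_{p_i}$, followed by $\mathcal O_C$.

Suppose that the centre has two objects. By $(*)$, the image of $\rho$ generates its target as a module. So $\rho$ defines a morphism
$$\varphi\colon Z=\bigsqcup_i\mathrm{Spec}\,\mathbb C[t_i]/(t_i^{k_i})\longrightarrow\mathbb P^1.$$

*Every fibre of $\varphi$ has length at most two.* Otherwise some subscheme of length three lies in a fibre. It corresponds to three objects $\mathcal A$ of the leaves, and for these the restriction of $\rho$ has rank one. Lemma 2.1 gives $d(\mathcal L_{\mathcal A}y_1,y_2)=3$, a contradiction.

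A nonempty fibre is thus one reduced point, two reduced points, or one double point. Lift $\varphi$ to each $\mathbb C[[t_i]]$, with ramification index one at the reduced points of fibres and two at the double points. There are at most two double points.

Choose a double cover $\pi\colon C\to\mathbb P^1$ with four branch points. Require that it be branched at the images of the double points and unbranched at the other values of $\varphi$. There are then distinct points $p_i\in C$ and isomorphisms $\widehat{\mathcal O}_{C,p_i}\cong\mathbb C[[t_i]]$ under which $\pi$ is the chosen lift.

Put $L=\pi^*\mathcal O(1)$, so that $H(\mathcal O_C,L)=V$. With suitable trivializations of $L$ at the $p_i$, restriction of sections to $Z$ is $\rho$. The functor $\mathbf R\mathrm{Hom}(\mathcal O_{p_i},-)$ depends only on the completion at $p_i$. Hence $\mathcal E$ is the directed collection of $k_i$ copies of each $\mathcal O_{p_i}$, followed by $\mathcal O_C$ and $L$. This is type (Q).

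From now on, assume that $\mathcal E$ is not a star. Lemmas 6.4 and 6.5 give:

$(**)$ *Every block of size at least three is split. At a heavy block, a point is shared by at most two neighbours, and if it is shared, both are light leaves.*

### 6.3. Case of $T=E_m$ or $\widetilde E_m$

If all blocks are light, Lemma 6.1 and [GL] give type (E). Suppose that some block is heavy.

The trivalent vertex $b$ has at most one neighbour that is a leaf. By Lemma 6.3, $b$ is the only heavy block. By $(**)$, its neighbours have three distinct points, so $|b|=2$. The morphism space of $b$ has three distinct graded lines, so it lies in a single degree.

Put $b$ first, and orient the arms outwards. Since $T$ is a tree, a nonzero higher product $m_j$ with $j\ge3$ needs at least four objects in the union of two adjacent blocks. So there are none. As $\mathrm{PGL}_2$ is transitive on triples of distinct points, $\mathcal E$ is determined by the lengths $a_1-1,a_2-1,a_3-1$ of its arms.

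On the orbifold projective line of type $(a_1,a_2,a_3)$, put $S_{i,j}=\mathcal O((j+1)\vec x_i)/\mathcal O(j\vec x_i)$. The full exceptional collection
$$\big(\mathcal O,\ \mathcal O(\vec c),\ (S_{i,a_i-1},\dots,S_{i,1})_{i=1,2,3}\big)$$
has exactly this shape, with three distinct points [GL]. The six possible trees give the six triples listed in (E).

### 6.4. Case of $T=A_m$, $D_m$ or $\widetilde D_m$

We first write $T$ as a path $v_1,\dots,v_s$, called the *spine*, with possibly a *fork* of two leaves attached at each end. We require the following.

(i) The leaves of the forks are light.

(ii) At each heavy $v_i$, the points of the neighbours on the left differ from those of the neighbours on the right.

(iii) If $s=1$ and $v_1$ is heavy, the two leaves of each fork have the same point.

Such a presentation exists in each case.

- For $A_m$, take the whole path as spine. By $(**)$, this can fail only for $A_3$ with a heavy middle vertex and two light leaves at the same point. In that case use the leaves as a fork.
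- For $D_m$ or $\widetilde D_m$ with $m\ge5$, take the usual forks. Lemma 6.3 gives (i), and $(**)$ gives (ii).
- For $D_4$, at least two leaves are light by Lemma 6.3. Use two light leaves as the fork, choosing the pair with a common point if there is one.
- For $\widetilde D_4$, all leaves are light by Lemma 6.3. Since $\mathcal E$ is not a star, the centre is split. Each of its two points belongs to exactly two leaves. Use these pairs as the forks.

Order the blocks from left to right. We specialize $\mathcal E$ to some $\mathcal E(\Gamma)$ in three steps.

*Step 1.* Specialize to the Yoneda algebra, as in Section 2.2.

*Step 2.* Suppose that $v_1$ is heavy and its fork has two distinct points. By (iii), $s\ge2$. By (ii), three distinct points occur at $v_1$. So $|v_1|=2$, and its morphism space lies in a single degree.

Choose a coordinate in which the point of $v_2$ is $\infty$ and the points of the fork are $\lambda,\mu$. Replace the latter by $\tau\lambda,\tau\mu$. The resulting algebras are isomorphic for $\tau\ne0$, and at $\tau=0$ the two points agree. Do the same at $v_s$.

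*Step 3.* Let $\Gamma$ have vertices $0,\dots,s$, and one edge from $i-1$ to $i$ for each object of $v_i$. For a left fork, add two edges from $0$ to a new vertex $-1$. For a right fork, add two edges from $s$ to a new vertex $s+1$.

By (ii) and Step 2, each morphism space in a heavy $v_i$ has a homogeneous basis $\xi^{i-1},\xi^i$ such that $\xi^{i-1}$ annihilates the right neighbours and $\xi^i$ annihilates the left neighbours. In a split block, take the idempotents. Label a generator between two adjacent blocks by the common vertex of the corresponding edges of $\Gamma$.

Products of composable generators with different labels vanish. Products with the same label are nonzero, and rescaling makes their coefficients equal to $1$. Thus we have the algebra of $\mathcal E(\Gamma)$ for a suitable grading, except that the morphisms between the two objects of each fork are missing.

For a left fork $(g,h)$, adjoin the missing elements $\xi^0_{gh}$ and $\xi^{-1}_{gh}$, with the multiplication of $\mathcal E(\Gamma)$. The degree of $\xi^0_{gh}$ is forced. Give $\xi^{-1}_{gh}$ degree one higher, and put
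$$\partial\xi^0_{gh}=\tau\,\xi^{-1}_{gh}.$$
This differential satisfies the Leibniz rule. Indeed, $\xi^0_{gh}$ is not a product, and $\xi^{-1}_{gh}$ annihilates all non-identity generators. Treat a right fork in the same way.

For $\tau\ne0$, the algebra from Step 2 is a quasi-isomorphic subalgebra. For $\tau=0$, we obtain $\mathcal E(\Gamma)$. So $\mathcal E$ is of type (S).

By Lemma 6.1, all cases have been covered. Finally, type (Q) has length at most $6$, and type (E) has length at most $10$. This completes the proof of Theorem 1.1. ∎

## 7. The number of full exceptional collections

*Proof of Corollary 1.3.* (1) Shifts and autoequivalences preserve the numbers $d$. So finiteness of $e_G(\mathcal D)$ implies finite mutation type. Apply Theorem 1.1 to the connected components of a full exceptional collection.

(2) Suppose that $\mathrm{FEC}(\mathcal D)/\mathbb Z^n$ is finite. Consider a pair $(X_0,X_1)$ with $d\ge2$, and its successive mutations $(X_j,X_{j+1})$. Put $a_j=\dim H(X_0\oplus X_1,X_j)$. The triangles (2.1) give $a_{j-1}+a_{j+1}\ge2a_j$, and $a_0<a_1$. So the $X_j$ are distinct up to shift.

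It follows that $d\le1$ in every full exceptional collection. By Theorem 1.2 and Lemma 6.1, each component generates the derived category of a Dynkin or extended Dynkin quiver. The extended case contains a pair with $d=2$, so it is excluded.

Conversely, the derived category of a Dynkin quiver has finitely many indecomposable objects up to shift. ∎

The families (B) and (Q) cannot be omitted from the classification.

**Proposition 7.1.** *No mutation of a collection of type* (S) *contains an unsplit triple with numbers $(2,2,2)$. Consequently, type* (B) *with $n\ge3$, and type* (Q) *with three equal points, are not mutation equivalent to type* (S).

*Proof.* By Lemma 2.3, every mutation of $\mathcal E(\Gamma)$ has the form $\mathcal E(\Gamma')$. In such a collection, every triple with numbers $(2,2,2)$ is split.

Now take a family whose special fibre is $2$-bounded, and such a triple in a mutation of its general fibre. By semicontinuity, the corresponding triple in the special fibre also has numbers $(2,2,2)$. The morphism spaces are therefore locally free, and composition varies algebraically with $\tau$. Being split is an open condition, namely the non-vanishing of the discriminant of $R$. So splitness passes from the special fibre to the general one. Apply this along the chain of specializations. ∎

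**Remark 7.2.** Finite mutation type does not imply that $e_G(\mathcal D)$ is finite. Let $\Gamma$ consist of three parallel edges, with $S_i=\mathbb C_p\oplus\mathbb C_q[w_i]$. Up to shifts, left mutation of the first pair replaces $(w_1,w_2)$ by $(2w_1-w_2,w_1)$. If $w_1\ne w_2$, the gap between the two degrees in $H(E_1,E_3)$ is unbounded on the orbit. So $e_G(\mathcal D)$ is infinite for every $G$.

Theorem 1.1 settles the finiteness question for total dimensions, which is unaffected by regrading. We do not determine here which gradings and deformations within the list give a finite $e_G(\mathcal D)$.
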